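\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[a4paper,margin=1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\be}{\mathbf e}
\newcommand{\bV}{\mathbf V}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
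\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Polynomials in unitarily invariant matrices]{Bulk universality for polynomials in unitarily invariant random matrices with applications to free denoising}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study self-adjoint polynomials in independent unitarily invariant random matrices with prescribed spectra, on the scale of single eigenvalues. The limiting spectral distributions of the matrices may be any compactly supported measures with infinite support, and the polynomial may be any noncomposite polynomial involving at least two of the matrices. We construct an open set of energies which carries the entire absolutely continuous part of the limiting distribution of the polynomial. At each of these energies the optimal local law holds, the eigenvectors thermalize, and the eigenvalues converge to the sine process. The main new step is a proof that the matrix-valued subordination equations are stable at almost every energy in the bulk.

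As an application we show that the free denoiser $\tau[f(a_1)\mid P(a_1,\dots,a_n)]$ is asymptotically optimal among all estimators of the signal whenever the distribution of $P(a_1,\dots,a_n)$ is absolutely continuous.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Voiculescu showed in \cite{V91} that freeness describes independent unitarily invariant random matrices of large size. Let $D_1,\dots,D_n$ be Hermitian $N\times N$ matrices of bounded norm whose spectral distributions converge to $\mu_1,\dots,\mu_n$. Let $U_1,\dots,U_n$ be independent Haar unitaries, let $P$ be a self-adjoint noncommutative polynomial, and put
\[
 X_i=U_iD_iU_i^*,\qquad H=P(X_1,\dots,X_n).
\]
The spectral distribution of $H$ converges to the distribution $\nu$ of $P(a)=P(a_1,\dots,a_n)$, where the $a_i$ are free with distributions $\mu_i$. The measure $\nu$ can be computed by linearization \cite{BMS,LS}. Celestino, Lehner and Szpojankowski \cite{CLS} extended this computation to $c$-free variables, and obtained from it the conditional expectations $\tau[f(a_i)\mid P(a)]=h(P(a))$. All of these results describe averages over a positive fraction of the spectrum of $H$.

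In this paper we pass to single eigenvalues $\lambda_\alpha$ and single eigenvectors $u_\alpha$ of $H$. We assume that the $\mu_i$ have infinite support, that at least two variables occur in $P$, and that $P$ is not a univariate polynomial of degree at least two in another polynomial. We assume no regularity of the $\mu_i$ and no rate of convergence. We construct an open set $\cR\subset\R$ which carries the whole absolutely continuous part of $\nu$, and on which $\nu$ has a positive analytic density $\rho$ (Theorem~\ref{thm:regular} and Proposition~\ref{prop:stab}). At every $E\in\cR$ the following hold.
\begin{enumerate}[label=(\roman*)]
\item The Cauchy transform of $H$ at $E+\ii\eta$ is deterministic up to the optimal error $1/(N\eta)$ (Theorem~\ref{thm:local}).
\item For all eigenvalues near $E$ we have $\langle u_\alpha,f(X_i)u_\beta\rangle\approx\delta_{\alpha\beta}h(E)$, where $h$ is the function above (Theorem~\ref{thm:eth}).
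\item The points $N\rho(E)(\lambda_\alpha-E)$ converge to the sine process (Theorem~\ref{thm:sine}).
\end{enumerate}

For the sum $X_1+X_2$, local laws are due to Kargin \cite{Ka} and to Bao, Erd\H{o}s and Schnelli \cite{BES}, and bulk universality is due to Che and Landon \cite{CL}. A local law for the product was proved by Ding and Ji \cite{DJ}. Figalli and Guionnet \cite{FG} proved universality for polynomials which are small perturbations of a single Gaussian matrix. For general polynomials the known results concern Wigner matrices. Erd\H{o}s, Kr\"uger and Nemish \cite{EKN} proved a local law under a stability hypothesis. Very recently Guionnet, Huang and Wang \cite{GHW} proved bulk universality for noncomposite polynomials in Wigner matrices at all but finitely many energies. In that setting all limit variables are semicircular, and the limiting equation is a finite polynomial system with an algebraic solution. For arbitrary $\mu_i$ the subordination functions are merely analytic in the upper half-plane, and it is not even clear that they stay away from the singularities of their own equation. To our knowledge, none of (i)--(iii) was known for general polynomials in this model.

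The proofs rest on two tools:
\begin{itemize}
\item alternating products of centred resolvents, which are familiar from the computation of spectra in free probability \cite{Le}. We show that a degeneracy of these products at a real energy $E$ would produce a factorization of $\det(E-P)$, and this is excluded by the free Bertini theorem of Vol\v{c}i\v{c} \cite{Vo}. This argument is the main new ingredient.
\item integration by parts on the unitary group, as in \cite{PV,Ka,BES}. The route from a two-resolvent estimate through thermalization to microscopic loop equations is the one taken for Wigner matrices in \cite{GHW}. The last step is a theorem of Bourgade and Huang \cite{BH}, and we include a short proof of the case we need.
\end{itemize}

Our motivation comes from free denoising. One observes $H$ and wants to recover the signal $f(X_1)$. F\'evrier, Nica and Szpojankowski \cite{FNS} proposed the estimator $h(H)$, which generalizes the shrinkage formulas of \cite{LP,BABP}, and showed that no fixed continuous function of $H$ does better in the limit. This leaves open whether an estimator could profit from the fine structure of the observed spectrum. We show that it cannot if $\nu$ is absolutely continuous (Theorem~\ref{thm:bayes}):
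\[
 \lim_{N\to\infty}\ \inf_{\widehat S}\ \EE\tr\bigl|f(X_1)-\widehat S(H)\bigr|^2
 =\bigl\|f(a_1)-\tau[f(a_1)\mid P(a)]\bigr\|_2^2 ,
\]
where the infimum runs over all measurable maps $\widehat S$. Thus the quantity computed in \cite{CLS} is the asymptotic Bayes estimator.

For example, the commutator $\ii[x_1,x_2]$ and the anticommutator $x_1x_2+x_2x_1$ are noncomposite, since neither is a multiple of the square of a linear form. Hence (i)--(iii) hold for them for all marginals with infinite support. We do not treat spectral edges, the Lebesgue null set of remaining bulk energies, or orthogonally invariant matrices.

The paper has the following structure. Section~\ref{sec:prelim} fixes the model and collects the facts we need on linearization and subordination. Section~\ref{sec:regular} contains the construction of $\cR$. The local law is proved in Section~\ref{sec:local}, thermalization in Section~\ref{sec:eth}, and universality in Section~\ref{sec:sine}. Section~\ref{sec:denoising} is devoted to denoising.

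\section{Preliminaries}\label{sec:prelim}

\subsection{The matrix model}
A nonconstant polynomial $P\in\C\langle x_1,\dots,x_n\rangle$ is \emph{composite} if $P=F(Q)$ for some $Q\in\C\langle x_1,\dots,x_n\rangle$ and some univariate polynomial $F$ of degree at least two. We fix a compact interval $I$ and make the following assumptions throughout.
\begin{enumerate}[label=(A\arabic*)]
\item $P$ is self-adjoint and not composite, and at least two letters occur in $P$.
\item $\mu_1,\dots,\mu_n$ are probability measures on $I$ with infinite support.
\item The $D_i$ are deterministic Hermitian $N\times N$ matrices with spectrum in $I$, and their spectral distributions $\mu_i^N$ converge weakly to $\mu_i$. The $U_i$ are independent Haar unitaries.
\end{enumerate}
The matrices $X_i$ and $H$ are as in the introduction, and $(u_\alpha)$ is an orthonormal eigenbasis of $H$ with eigenvalues $\lambda_\alpha$. The variables $a_i$ live in a tracial $W^*$-probability space $(\mathcal M,\tau)$.

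\begin{notation}
\begin{enumerate}[label=(\roman*)]
\item[]
\item A superscript $N$ on an object built from the $\mu_i$ means that they are replaced by the $\mu_i^N$. For example, $\nu^N$ is the distribution of $P$ in free variables with distributions $\mu_i^N$.
\item We write $\tr=\frac1N\Tr$ and $G_H(z)=\tr(z-H)^{-1}$. The bracket $\langle\,\cdot\,\rangle$ stands for $\id\otimes\tr$ on $M_d\otimes M_N$ and for $\id\otimes\tau$ on $M_d\otimes\mathcal M$. For $Y\in M_d\otimes M_N$ and $1\le j,k\le N$ we denote by $Y_{jk}\in M_d$ its blocks. We omit tensor signs.
\item We write $Y\prec Y'$ if for all $\varepsilon,D>0$ we have $|Y|\le N^\varepsilon Y'$ with probability at least $1-N^{-D}$ for large $N$. An event of such probability is said to hold \emph{with overwhelming probability}. The random variables to which we apply this are bounded by fixed powers of $N$, so these bounds pass to moments. The symbol $\lesssim$ hides constants independent of $N$.
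\end{enumerate}
\end{notation}

\subsection{Linearization}
Index vectors by the words $w$ of length at most $\deg P$. Let $J$ be the matrix with $J_{w,w}=1$, $J_{x_iw,w}=-x_i$ and all other entries zero. It is unipotent, and $J^{-1}e_\emptyset$ is the column of all these words. Hence $P=e_\emptyset^*(J^*)^{-1}C_PJ^{-1}e_\emptyset$ for a Hermitian scalar matrix $C_P$. Put
\[
 L(z)=\begin{pmatrix}z&0&-e_\emptyset^*\\0&-C_P&J^*\\-e_\emptyset&J&0\end{pmatrix}
 =b(z)-\sum_{i=1}^nA_ix_i .
\]
Here $A_i,b(0)\in M_d$ are Hermitian and $b(z)=b(0)+z\be\be^*$, where $\be$ is the first basis vector of $\C^d$. The lower right $2\times2$ block of $L$ has a polynomial inverse, and its Schur complement is $z-P$. Consequently
\begin{equation}\label{eq:lin}
 \Psi(z):=L(z)^{-1}=\xi\,(z-P)^{-1}\xi^*+R,\qquad \det L(z)(X)=\pm\det(z-P(X)).
\end{equation}
In this formula $\xi$ is a column of polynomials with $\be^*\xi=1$, and $R=R^*$ is a matrix of polynomials with $R\be=0$, namely the inverse just mentioned. Since this inverse is a polynomial, the matrices $R(0)A_i$ are jointly nilpotent.

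\subsection{Subordination}
Evaluate $\Psi$ at $a_1,\dots,a_n$. For $z\in\C^+$ put
\begin{equation}\label{eq:omega}
 m=\langle\Psi(z)\rangle,\qquad \omega_i=\bigl(1+A_i\langle a_i\Psi(z)\rangle\bigr)m^{-1},
\end{equation}
\[
 M_i(t)=(\omega_i-tA_i)^{-1},\qquad K_i(t)=M_i(t)m^{-1}-1,\qquad \Gamma_i=\Im\omega_i .
\]
The entry $m_{11}$ is the Cauchy transform $G_\nu$. On $n$-tuples of $d\times d$ matrices define
\[
 (\cT^+S)_i=\sum_{j\ne i}\int K_iS_jK_i\,d\mu_i,\qquad
 (\cT^-S)_i=\sum_{j\ne i}\int K_iS_jK_i^*\,d\mu_i .
\]
The next proposition is valid for all probability measures on $I$, in particular for the $\mu_i^N$.

\begin{proposition}\label{prop:sub}
The matrix $m(z)$ is invertible for large $z$, hence outside a discrete subset of $\C^+$. At such points $\omega_i-tA_i$ is invertible for $t\in\supp\mu_i$, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item For bounded $f$ we have $\langle f(a_i)\Psi\rangle=\int fM_i\,d\mu_i$. Moreover
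\begin{equation}\label{eq:sub}
 m=\int M_i\,d\mu_i\quad(1\le i\le n),\qquad \sum_i\omega_i=b+(n-1)m^{-1}.
\end{equation}
\item $\Gamma_i\ge0$, and with $\Lambda_i=\int K_i^*\Gamma_iK_i\,d\mu_i$ we have
\begin{equation}\label{eq:flux}
 \Gamma_i=\Im b+\sum_{j\ne i}\Lambda_j,\qquad \Im m^{-1}=\Gamma_i+\Lambda_i .
\end{equation}
\item The spectral radii of $\cT^\pm$ are at most $1$, and $\det(1-\cT^+)\to1$ as $z\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
First replace $b(z)$ by any $b$ with $\Im b>0$. The subordination theorem \cite{V00,BMS}, applied to $A_ia_i$ and the sum of the other terms, says that the conditional expectation of $\Psi$ onto $M_d\otimes W^*(a_i)$ is $(\omega_i-A_ia_i)^{-1}$ for a matrix $\omega_i$ with $\Im\omega_i\ge\Im b$. Multiplying by $\omega_i-A_ia_i$ and averaging gives \eqref{eq:omega}. Summing \eqref{eq:omega} over $i$ and using $\langle L\Psi\rangle=1$ gives (i).

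Part (ii) follows from \eqref{eq:sub}, from $\Im Y^{-1}=-(Y^{-1})^*(\Im Y)Y^{-1}$ and from $\int K_i\,d\mu_i=0$. It says that the adjoint of the positive map $\cT^-$ sends the positive definite tuple $(\Gamma_i)$ to $(\Gamma_i-\Im b)$. Thus $\cT^-$ has spectral radius at most $1$. By the Cauchy--Schwarz inequality,
\[
 \|(\cT^+)^k\|\lesssim\sum_{i_1\ne i_2\ne\dots\ne i_k}\int\|K_{i_1}(t_1)\cdots K_{i_k}(t_k)\|_{\rm HS}^2\prod_ld\mu_{i_l}(t_l)\lesssim\|(\cT^-)^k\|,
\]
so the same is true for $\cT^+$. Now take $b=b(z)+\ii\varepsilon$ and let $\varepsilon\downarrow0$. Since $L(z)$ is invertible, everything passes to the limit wherever $m(z)$ is invertible.

As $z\to\infty$ we have $b(z)^{-1}\to R(0)$. Hence $\Psi b=(1-\sum_ib^{-1}A_ia_i)^{-1}$ converges in norm to a matrix which is unipotent upper triangular in a suitable basis of $\C^d$. It follows that $m$ is invertible for large $z$, that the $K_i$ have strictly upper triangular limits, and that the limit of $\cT^+$ is nilpotent.
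\end{proof}

\subsection{Two irreducibility theorems}
The first result is the only place where noncompositeness enters. It is \cite[Corollary 4.1]{Vo}, which relies on \cite{HKV}.

\begin{theorem}\label{thm:bertini}
If $P$ is not composite, then for all but finitely many $E\in\C$ and all large $N$, the determinant $\det(E-P(X))$ is an irreducible polynomial in the entries of $X\in M_N^n$.
\end{theorem}

The second is the Perron--Frobenius theorem of Evans and H{\o}egh-Krohn \cite{EH}.

\begin{theorem}\label{thm:PF}
Let $T\ne0$ be a positive map on a finite-dimensional $C^*$-algebra $\mathcal A$. If $T(p\mathcal Ap)\subset p\mathcal Ap$ holds for no projection $p\ne0,1$, then the spectral radius of $T$ is an algebraically simple eigenvalue.
\end{theorem}

\section{Regular energies}\label{sec:regular}

In this section we study the system \eqref{eq:sub} on the real line.

\begin{definition}
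An energy $E\in\R$ is \emph{regular} if $m$ and the $\omega_i$ converge along $z=E+\ii\eta$ as $\eta\downarrow0$, if the limit $m$ is invertible with $\Im m_{11}<0$, and if the limits satisfy the following conditions.
\begin{enumerate}[label=(R\arabic*)]
\item The matrices $\omega_i-tA_i$ are invertible for all $t\in I$.
\item The map $1-\cT^+$ is invertible and $\dim\ker(1-\cT^-)\le1$.
\end{enumerate}
The set of regular energies is denoted by $\cR$.
\end{definition}

\begin{theorem}\label{thm:regular}
The absolutely continuous part of $\nu$ is carried by $\cR$.
\end{theorem}

\subsection{Boundary values}
We first discard a Lebesgue null set of energies.

\begin{lemma}\label{lem:generic}
For almost every $E$ the limits $m$ and $\omega_i$ exist, $m$ is invertible, and the following hold.
\begin{enumerate}[label=(\roman*)]
\item The polynomial $q_i(t)=\det(\omega_i-tA_i)$ is nonzero and does not vanish at any atom of $\mu_i$. In particular $K_i$ is a matrix of rational functions.
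\item There is a linear functional $\varphi_i$ on $\C(t)$ with $\varphi_i(1)=1$ and $\varphi_i(K_i)=0$.
\item $\det(1-\cT^+(E+\ii\eta))$ has a nonzero limit.
\item $\det(E-P(X))$ is irreducible for all large $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the field of quotients of bounded analytic functions on $\C^+$. Each nonzero element has finite nonzero vertical limits almost everywhere \cite[Chapter 2]{Du}. The field contains the Cauchy transforms of compactly supported complex measures, and hence the entries of $m$ and $\omega_i$. It also contains $\det(1-\cT^+)$, which is bounded by $2^{nd^2}$. Applying this to $\det m$, to $\det(1-\cT^+)$ and to $q_i(t)$ for countably many $t\in\supp\mu_i$, we obtain the first assertion, (i) and (iii). Part (iv) is Theorem~\ref{thm:bertini}.

The entries of $q_iK_i$ are polynomials in $t$ of degree at most $d$ with coefficients in the same field. Let $r$ be the dimension of their span for generic $z$. For $z\in\C^+$, integration against $\mu_i/q_i$ annihilates them but not $q_i$. So the generic dimension becomes $r+1$ when $q_i$ is added. These dimensions are detected by minors of the coefficient matrices, and therefore keep their values at almost every $E$. Thus $1$ is not in the span of the entries of $K_i$, which is (ii).
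\end{proof}

The functional $\varphi_i$ replaces the integral against $\mu_i$, which is not available as long as $K_i$ may have poles on the support. We will use repeatedly that if a rational vector function takes its values in a subspace, then its image under $\varphi_i$ lies in that subspace.

\subsection{Invariant subspaces}
Fix $E$ as in Lemma~\ref{lem:generic}. Put
\[
 B_i(t)=m(\omega_i-tA_i)=(1+K_i(t))^{-1},\qquad \ell(x)=mL(E)=1+\sum_i\bigl(B_i(x_i)-1\bigr).
\]
The last equality is the second equation in \eqref{eq:sub}. We call a subspace of $\C^d$ \emph{invariant} if it is invariant under all $B_i(t)$, or equivalently under all $K_i(t)$. The pencils $B_i$ and $\ell$ then act on the subspace and on the quotient. Such a subquotient is called \emph{trivial} if the determinant of $\ell(X)$ on it is a nonzero constant for arbitrarily large $N$. By \eqref{eq:lin} and Lemma~\ref{lem:generic}(iv),
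\begin{equation}\label{eq:dichotomy}
 \text{if $V$ is invariant, then $V$ or $\C^d/V$ is trivial.}
\end{equation}

\begin{lemma}\label{lem:trivial}
On a trivial subquotient the matrices $K_i(t)$ are simultaneously strictly triangular. In particular $B_i(t)$ is invertible on it for every $t\in\C$.
\end{lemma}

\begin{proof}
Write $\ell=\ell(0)(1-\sum_iY_ix_i)$ on the subquotient. Expanding $\log\det(1-\sum_iY_iX_i)=0$ gives $\sum_{|w|=k}\Tr w(Y)\Tr w(X)=0$ for all $k\ge1$. Traces of cyclically inequivalent words are linearly independent functions for large $N$. So all nonempty words in the $Y_i$ have trace zero, and the $Y_i$ generate a nilpotent algebra. Hence they have a common null vector $v\neq0$.

For this vector $B_i(t)v=B_i(0)v$, that is, $(1+K_i(t))B_i(0)v=v$. Applying $\varphi_i$ gives $B_i(0)v=v$, and therefore $K_i(t)v=0$ for all $i$. The quotient by $\C v$ is again trivial, and we conclude by induction.
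\end{proof}

A \emph{family} is an $n$-tuple $Y=(Y_i)$ of subspaces of $\C^d$. The family with all $Y_i=\C^d$ is denoted by $\bV$. For a subspace $W$ let $K_iW$ be the span of all vectors $K_i(t)w$ with $w\in W$, and define
\[
 (\cK Y)_i=K_i\sum_{j\ne i}Y_j .
\]
A family is \emph{stable} if $\cK Y\subset Y$. It is \emph{nilpotent} if $\cK^kY=0$ for some $k$, and \emph{conilpotent} if $\cK^k\bV\subset Y$ for some $k$. A \emph{null vector} of $B_i$ is a vector $v\ne0$ with $B_i(t_0)v=0$ for some $t_0\in\C$.

The next lemma turns stable families into invariant subspaces.

\begin{lemma}\label{lem:key}
Let $Y\ne0$ be a family with $Y_i=(\cK Y)_i+Y_i^0$, where each $Y_i^0$ is zero or spanned by null vectors of $B_i$. Put $V=\sum_iY_i$ and $W_i=\sum_{j\ne i}Y_j$. Then $V$ is invariant, $\C^d/V$ is trivial, and for every $i$
\begin{equation}\label{eq:key}
 K_iV\subset Y_i,\qquad V=W_i+mA_iV,\qquad V=\operatorname{span}\{B_i(t)^{-1}w:w\in W_i\}+Y_i^0 .
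\end{equation}
\end{lemma}

\begin{proof}
Fix $i$ and write $B_i(t)=B_i(0)-tA$ with $A=mA_i$. Let $V'$ be the right hand side of the last identity in \eqref{eq:key}. Since $\varphi_i(B_i^{-1})=1$, we have $W_i\subset V'$. Hence $V'=W_i+K_iW_i+Y_i^0=V$.

For $w\in W_i$, and for a null vector $v\in Y_i^0$ belonging to $t_0$, we have
\[
 B_i(t)^{-1}A\,B_i(s)^{-1}w=\frac{K_i(t)-K_i(s)}{t-s}\,w\in Y_i,\qquad
 B_i(t)^{-1}Av=\frac v{t_0-t}\in Y_i .
\]
Thus $B_i(t)^{-1}AV\subset Y_i$. Applying $\varphi_i$ gives $AV\subset Y_i$, and subtracting gives $K_iAV\subset Y_i$. On the other hand, the identities
\[
 B_i(t)B_i(s)^{-1}w=w+(s-t)AB_i(s)^{-1}w,\qquad B_i(t)v=(t_0-t)Av
\]
show that $B_i(t)V\subset W_i+AV\subset V$. For generic $t$ the matrix $B_i(t)$ is injective, so these inclusions are equalities. Hence $V$ is invariant, and $K_iV\subset K_iW_i+K_iAV\subset Y_i$.

Suppose that $V$ were trivial. By Lemma~\ref{lem:trivial} all $Y_i^0$ would vanish, so that $V\subset\sum_iK_iV$. This is impossible for strictly triangular $K_i$ and $V\ne0$. By \eqref{eq:dichotomy}, $\C^d/V$ is trivial.
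\end{proof}

\begin{corollary}\label{cor:key}
\begin{enumerate}[label=(\roman*)]
\item[]
\item A stable family $Y$ is conilpotent if it is not nilpotent, or if some $Y_i$ contains a null vector of $B_i$.
\item The family $\bV$ is not nilpotent.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) In the first case the decreasing sequence $\cK^kY$ stabilizes at a family $Y'=\cK Y'\ne0$. In the second case let $Y'\subset Y$ be the smallest stable family containing the null vector in its $i$-th component. Lemma~\ref{lem:key} applies to $Y'$ in both cases. By Lemma~\ref{lem:trivial}, any product of $d$ factors $K_j(t)$ maps $\C^d$ into $V$, and one more factor $K_i(t)$ maps $V$ into $Y_i'$. So $\cK^{d+1}\bV\subset Y'\subset Y$.

(ii) Let $\mathbf K(X)$ be the $n\times n$ block matrix with entries $K_i(X_i)$ for $j\ne i$ and zeros on the diagonal. Then $1-\mathbf K$ is the block diagonal matrix with entries $1+K_i$, minus the product of the column $(K_i)_i$ and the row $(1,\dots,1)$. Sylvester's determinant identity gives, for generic $X$,
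\[
 \det\ell(X)=\det\bigl(1-\mathbf K(X)\bigr)\prod_i\det B_i(X_i).
\]
If $\bV$ is nilpotent, then so is $\mathbf K(X)$, and the first factor equals $1$. The irreducible polynomial $\det(E-P(X))$ then depends on only one of the matrices $X_i$.

However, it depends on $X_j$ whenever $x_j$ occurs in $P$ and $N$ is large. Indeed, the part of $P$ of highest degree in $x_j$ is a nonzero polynomial, and by Amitsur's theorem its value at generic matrices of large size is invertible. This contradicts (A1).
\end{proof}

\subsection{Stability at almost every energy}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
The absolutely continuous part of $\nu$ has density $-\frac1\pi\Im m_{11}$. So it suffices to show that $E$ is regular if it is as in Lemma~\ref{lem:generic} and $\Im m_{11}<0$. The limits $\Gamma_i,\Lambda_i\ge0$ exist, and \eqref{eq:flux} becomes
\begin{equation}\label{eq:fluxE}
 \Gamma_i=\sum_{j\ne i}\Lambda_j,\qquad \sum_j\Lambda_j=\Im m^{-1}\ne0 .
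\end{equation}

\emph{Step 1: the family $Z_i=\ker\Gamma_i$ is stable.}
Let $\sigma_i$ be a weak limit point, as $\eta\downarrow0$, of the positive matrix measures $K_i^*\Gamma_iK_i\,\mu_i$ taken at $E+\ii\eta$. Its total mass is $\Lambda_i$. Away from the zeros of $q_i$ it equals $K_i^*\Gamma_iK_i\,\mu_i$ taken at $E$. Since $K_iB_i=1-B_i$, we have $B_i^*\sigma_iB_i=(1-B_i)^*\Gamma_i(1-B_i)\mu_i$ on all of $I$. A zero $t_0$ of $q_i$ is not an atom of $\mu_i$. Therefore
\begin{equation}\label{eq:defect}
 \Lambda_i=\int K_i^*\Gamma_iK_i\,d\mu_i+\sum_{q_i(t_0)=0}\sigma_i(\{t_0\}),\qquad \sigma_i(\{t_0\})B_i(t_0)=0 .
\end{equation}
If $w\in Z_j$ and $j\ne i$, then $\Lambda_iw=0$ by \eqref{eq:fluxE}. By \eqref{eq:defect} and (A2), the rational function $\Gamma_iK_i(t)w$ vanishes at infinitely many points, hence identically. So $Z$ is stable.

\emph{Step 2: $Z$ is not conilpotent.}
Suppose that it is. By Corollary~\ref{cor:key}(ii) it is then not nilpotent, so it contains a family $Y=\cK Y\ne0$. Let $V$ and $W_i$ be as in Lemma~\ref{lem:key}, with all $Y_i^0=0$.

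Let $\sigma=\sigma_i(\{t_0\})$ for a zero $t_0$ of $q_i$. Since $0\le\sigma\le\Lambda_i$, we have $\sigma W_i=0$. From $\sigma B_i(t_0)=0$ we get $\sigma B_i(t)=(t_0-t)\sigma mA_i$, and so
\[
 \sigma mA_iB_i(t)^{-1}w=\frac{\sigma w}{t_0-t}=0\qquad(w\in W_i).
\]
By \eqref{eq:key} this gives first $\sigma mA_iV=0$ and then $\sigma V=0$. Thus $\sigma$ factors through $\C^d/V$, where $B_i(t_0)$ is invertible by Lemma~\ref{lem:trivial}. It follows that $\sigma=0$.

Now \eqref{eq:fluxE} and \eqref{eq:defect} give $\Gamma_j=\sum_{i\ne j}\int K_i^*\Gamma_iK_i\,d\mu_i$. Iterating $k$ times, with $\cK^k\bV\subset Z$, we find that all $\Gamma_j$ vanish. This contradicts \eqref{eq:fluxE}.

\emph{Step 3: condition (R1).}
If $(\omega_i-t_0A_i)v=0$ with $t_0$ real, then $v^*\Gamma_iv=0$, so $v\in Z_i$. By Step 2 and Corollary~\ref{cor:key}(i), $v=0$. This proves (R1). Consequently $\cT^\pm(E+\ii\eta)\to\cT^\pm(E)$. So $1-\cT^+$ is invertible by Lemma~\ref{lem:generic}(iii), and $\cT^-$ has spectral radius at most $1$.

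\emph{Step 4: the eigenvalue $1$ of $\cT^-$.}
Take a maximal chain $0=Y^0\subset\dots\subset Y^r=\bV$ of stable families. Call $p$ \emph{active} if $\cK Y^p\not\subset Y^{p-1}$. In this case $\cK Y^p+Y^{p-1}=Y^p$ by maximality, so no power of $\cK$ maps $Y^p$ into $Y^{p-1}$. In particular $Y^p$ is not nilpotent, hence conilpotent, and no larger index can be active. Thus at most one index is active.

Choose in each of the $n$ copies of $\C^d$ an orthonormal basis adapted to the chain. Then $\cT^-$ is block triangular, with diagonal blocks indexed by pairs $(p,p')$, and such a block vanishes unless $p=p'$ is active. The remaining block is a positive map on $\bigoplus_i\operatorname{End}(Y_i^p/Y_i^{p-1})$. By (A2), a projection as in Theorem~\ref{thm:PF} would give a stable family strictly between $Y^{p-1}$ and $Y^p$. Hence that theorem applies, and $1$ is at most a simple eigenvalue of $\cT^-$.
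\end{proof}

\subsection{The linearized equation}
We now put the result into the form in which it will be used. For an $M_d$-valued measure $\gamma$ on $I$ write $\gamma[f]=\int f\,d\gamma$, and let
\[
 \|\gamma\|=\sup\{\|\gamma[f]\|:\|f\|_{H^1(I)}\le1\}
\]
be its norm in the dual of the Sobolev space $H^1(I)$. Multiplication by a Lipschitz function is bounded for this norm, and bounded weakly convergent sequences of measures converge in it. If $c_k$ is the cosine basis of $I$, so that $|c_k|\le1$, then
\begin{equation}\label{eq:cos}
 \|\gamma\|^2\lesssim\sum_{k\ge0}(1+k^2)^{-1}\|\gamma[c_k]\|^2 .
\end{equation}
Let $\fX$ be the Banach space of $n$-tuples $\gamma=(\gamma_i)$ of $M_d$-valued functionals on $H^1(I)$ with a common total mass $\gamma[1]$. Define
\begin{align*}
 \cQ_i(\gamma,\gamma')[f]&=\gamma_i[f]A_i\gamma_i'[t]-\gamma_i[tf]A_i\gamma'[1],\\
 \cE_i(\gamma)&=\gamma_i-\mu_i\,\gamma[1]+\cQ_i(\gamma,\gamma),\\
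 \cB_z(\gamma)&=b(z)\gamma[1]-\sum_iA_i\gamma_i[t].
\end{align*}
The tuple $\fm(z)=(M_i\mu_i)_i$ satisfies $1+A_i\fm_i[t]=\omega_im$, and hence $\cE(\fm(z))=0$ and $\cB_z(\fm(z))=1$. At a regular energy $E$ both $\fm^+=\fm(E)$ and its adjoint $\fm^-$ solve these equations. We put
\begin{equation}\label{eq:Theta}
 \rho=-\frac1\pi\Im m_{11},\qquad \Theta=\frac{\fm^--\fm^+}{2\pi\ii\rho},\qquad\text{so that}\quad \Theta[1]_{11}=1,
\end{equation}
and we define linear maps on $\fX$ by
\[
 \cL^\pm\upsilon=\Bigl(\bigl(\upsilon_i-\mu_i\upsilon[1]+\cQ_i(\fm^+,\upsilon)+\cQ_i(\upsilon,\fm^\pm)\bigr)_i,\ \cB_E(\upsilon)\Bigr).
\]

\begin{proposition}\label{prop:stab}
The set $\cR$ is open. Let $\cJ\subset\cR$ be compact.
\begin{enumerate}[label=(\roman*)]
\item The functions $m,\omega_i$, and for large $N$ the functions $m^N,\omega_i^N$, continue analytically from $\C^+$ to a fixed complex neighbourhood of $\cJ$, and the latter converge uniformly to the former. In particular $\nu$ and $\nu^N$ have positive analytic densities $\rho$ and $\rho^N$ near $\cJ$.
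\item Uniformly in $E\in\cJ$, both for the $\mu_i$ and for the $\mu_i^N$ with $N$ large,
\[
 \|\upsilon\|\lesssim\|\cL^+\upsilon\|,\qquad
 \bigl\|\upsilon-\upsilon[1]_{11}\Theta\bigr\|\lesssim\|\cL^-\upsilon\|,\qquad
 \|\cQ(\Theta,\Theta)\|\gtrsim1 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E\in\cR$. A superscript $+$ on $m,\omega_i,M_i$ denotes the matrix itself, and a superscript $-$ its adjoint. Consider the linear system
\begin{equation}\label{eq:linsys}
 y=\int M_iR_iM_i^\pm\,d\mu_i\quad(1\le i\le n),\qquad \sum_iR_i=(n-1)m^{-1}y\,(m^\pm)^{-1}
\end{equation}
for matrices $y,R_1,\dots,R_n$. Put $S_i=y-mR_im^\pm$. The second equation gives $\sum_iS_i=y$, so $mR_im^\pm=\sum_{j\ne i}S_j$, and $S$ determines the solution. The first equation becomes
\[
 S_i=\int K_i\Bigl(\sum_{j\ne i}S_j\Bigr)\bigl((m^\pm)^{-1}M_i^\pm-1\bigr)\,d\mu_i .
\]
For the sign $+$ this says that $(S_im^{-1})_i$ is fixed by $\cT^+$. For the sign $-$ it says that $S$ is fixed by $\cT^-$. By (R2), the solution space of \eqref{eq:linsys} is zero in the first case and at most one-dimensional in the second.

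With the sign $+$, the system \eqref{eq:linsys} is the linearization of \eqref{eq:sub} in the unknowns $(m,-\omega_i)$. By (R1) and the implicit function theorem, \eqref{eq:sub} has a locally unique solution near $E$, which is analytic in $z$ and weakly continuous in the measures. It coincides with $(m(z),\omega_i(z))$ at the points $E+\ii\eta$ with small $\eta$, hence on a half-disc. By \eqref{eq:omega}, $(m^N,\omega_i^N)\to(m,\omega_i)$ locally uniformly on this half-disc, so the same identification holds for the $\mu_i^N$. This proves (i). The remaining conditions in the definition of regularity are open, so $\cR$ is open.

The $i$-th component of $\cL^\pm\upsilon$ equals
\[
 \upsilon_i\,(\omega_i^\pm-tA_i)m^\pm-\mu_iM_i\bigl(\omega_i\upsilon[1]-A_i\upsilon_i[t]\bigr).
\]
By (R1), $\cL^\pm$ is a finite rank perturbation of an operator which is bounded below. It is therefore bounded below on every closed subspace on which it is injective. If $\cL^\pm\upsilon=0$, then $\upsilon_i=M_iR_iM_i^\pm\mu_i$ with $R_i=(\omega_i\upsilon[1]-A_i\upsilon_i[t])(m^\pm)^{-1}$, and $y=\upsilon[1]$ and the $R_i$ solve \eqref{eq:linsys}. Hence $\cL^+$ is injective and $\dim\ker\cL^-\le1$.

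Subtracting the equations for $\fm^-$ and $\fm^+$ gives $\cL^-\Theta=0$. It follows that $\cL^-$ is injective on the hyperplane $\upsilon[1]_{11}=0$, and that $\cL^+\Theta=(-2\pi\ii\rho\,\cQ(\Theta,\Theta),0)$. This proves the three inequalities at $E$. The lower bounds for $\cL^+$ on $\fX$ and for $\cL^-$ on the hyperplane survive small perturbations in norm, and the two identities for $\Theta$ hold for the $\mu_i^N$ as well. This gives the uniformity.
\end{proof}

\section{The local law}\label{sec:local}

In Sections~\ref{sec:local}--\ref{sec:sine}, $\Psi$ and $\xi$ are evaluated at $X_1,\dots,X_n$. All deterministic objects ($\fm$, $\Theta$, $\rho$, $\cE$, $\cL^\pm$) are formed from the measures $\mu_i^N$, and we drop the superscript inside proofs. For $z\notin\R$ define $\gamma(z)\in\fX$ and $\theta(z)$ by
\[
 \gamma_i(z)[f]=\langle f(X_i)\Psi(z)\rangle,\qquad \theta(z)=1+\tr|z-H|^{-1}.
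\]
The identity $L\Psi=1$ gives $\cB_z(\gamma(z))=1$.

\begin{theorem}\label{thm:local}
For every compact $\cJ\subset\cR$ there is $\eta_0>0$ with the following property. For every $\varepsilon>0$, uniformly in $z=E+\ii\eta$ with $E\in\cJ$ and $N^{-1+\varepsilon}\le\eta\le\eta_0$,
\[
 \|\gamma(z)-\fm^N(z)\|\prec\frac1{N\eta},\qquad\text{and in particular}\qquad |G_H(z)-G_{\nu^N}(z)|\prec\frac1{N\eta}.
\]
Moreover $\theta(z)\prec1$ for $1/N\lesssim\eta\le\eta_0$.
\end{theorem}

\subsection{Integration by parts}
Fix $i$, and let $e_{jk}$ be the matrix units of $M_N$. Let $\partial_{jk}$ be the derivation with $\partial_{jk}f(X_i)=[e_{jk},f(X_i)]$ which annihilates the other matrices $X_l$. It is a complex linear combination of generators of left translations of $U_i$, so $\EE\,\partial_{jk}Y=0$ for every smooth function $Y$ of the unitaries. We have
\[
 \partial_{jk}\Psi=\Psi A_i[e_{jk},X_i]\Psi,\qquad \frac1{N^2}\sum_{j,k}(Ye_{jk}Y')_{jk}=\langle Y\rangle\langle Y'\rangle .
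\]
These formulas give $N^{-2}\sum_{j,k}\partial_{jk}(f(X_i)\Psi)_{jk}=\cE_i(\gamma)[f]$. Hence, for every smooth scalar function $\Phi$ of the unitaries,
\begin{equation}\label{eq:ibp}
 \EE\bigl[\cE_i(\gamma(z))[f]\,\Phi\bigr]=-\frac1{N^2}\,\EE\sum_{j,k}\bigl(f(X_i)\Psi(z)\bigr)_{jk}\,\partial_{jk}\Phi .
\end{equation}

\begin{lemma}\label{lem:moment}
For $0<\eta=\Im z\le1$ and $p\in\mathbb N$ we have $\EE\|\cE(\gamma(z))\|^{2p}\le C_p(N\eta)^{-2p}\,\EE\,\theta(z)^{2p}$.
\end{lemma}

\begin{proof}
Since $\xi$ and $R$ are bounded, \eqref{eq:lin} gives
\[
 \|\Psi\|\lesssim1/\eta,\qquad \|\langle\Psi^*\Psi\rangle\|\lesssim\theta/\eta,\qquad \|\gamma_i[f]\|\lesssim\theta\|f\|_\infty .
\]
Let $|f|\le1$, and let $Z$ be an entry of $\cE_i(\gamma)[f]$. It is a quadratic polynomial in the entries of $\gamma_i[g]$ for $g\in\{1,t,f,tf\}$. We have
\[
 \partial_{jk}\gamma_i[g]=\langle[e_{jk},g(X_i)]\Psi\rangle+\langle g(X_i)\Psi A_i[e_{jk},X_i]\Psi\rangle .
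\]
Each entry of this matrix has the form $N^{-1}Y_{kj}$, where $Y\in M_N$ does not depend on $j,k$ and $\tr Y^*Y\lesssim\theta/\eta^3$. The Cauchy--Schwarz inequality gives
\[
 \frac1{N^2}\Bigl\|\sum_{j,k}(f(X_i)\Psi)_{jk}\,\partial_{jk}Z\Bigr\|\lesssim\frac\theta{N^2}\Bigl(\frac\theta\eta\Bigr)^{1/2}\Bigl(\frac\theta{\eta^3}\Bigr)^{1/2}=\frac{\theta^2}{(N\eta)^2},
\]
and the same bound holds for $\bar Z$. With $\Phi=Z^{p-1}\bar Z^p$ in \eqref{eq:ibp} we get $\EE|Z|^{2p}\le C_p(N\eta)^{-2}\EE[\theta^2|Z|^{2p-2}]$. H\"older's inequality now proves the asserted bound for $Z$, uniformly in $f$. The lemma follows from \eqref{eq:cos} and Minkowski's inequality.
\end{proof}

\subsection{Descent to small scales}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
The difference $\Delta=\gamma(z)-\fm(z)$ satisfies $\cB_z(\Delta)=0$. Therefore
\[
 (\cE(\gamma(z)),0)=\cL^+\Delta+O\bigl((\eta+\|\Delta\|)\|\Delta\|\bigr).
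\]
By Proposition~\ref{prop:stab} there are $\eta_0,c_0>0$ such that for $\eta\le\eta_0$
\begin{equation}\label{eq:gap}
 \|\Delta\|\le c_0\quad\Longrightarrow\quad\|\Delta\|\lesssim\|\cE(\gamma(z))\| .
\end{equation}
At $\eta=\eta_0$, asymptotic freeness gives $\|\Delta\|\to0$ in probability. There $\|\Delta\|$ is an $O(N^{-1/2})$-Lipschitz function of the $U_i$ in the Hilbert--Schmidt metric. By concentration on the unitary group \cite[Section 4.4]{AGZ}, $\|\Delta\|\le c_0/2$ with overwhelming probability.

We also use two elementary bounds. For $\eta'\le\eta\le\eta_0$,
\begin{equation}\label{eq:theta}
 \theta(E+\ii\eta')\le\frac\eta{\eta'}\,\theta(E+\ii\eta),\qquad
 \theta(E+\ii\eta)\lesssim1+\sum_{k\ge0:\,2^k\eta\le\eta_0}\bigl|\Im G_H(E+\ii2^k\eta)\bigr| .
\end{equation}
Suppose that, with overwhelming probability, $\|\Delta\|\le c_0/2$ at all heights in $[\eta,\eta_0]$. Then $\theta\prec1$ at these heights by the second bound. Consider the heights $\eta'\le\eta$ with $\eta'\ge\max(\eta N^{-\varepsilon/2},N^{-1+\varepsilon})$. There the first bound gives $\theta\prec N^{\varepsilon/2}$, and Lemma~\ref{lem:moment} gives $\|\cE(\gamma)\|\prec N^{-\varepsilon/2}$. This holds simultaneously at all these heights, because all functions involved are $N^C$-Lipschitz in $z$. By \eqref{eq:gap} and continuity in $\eta'$, the bound $\|\Delta\|\le c_0/2$ extends to them.

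After finitely many steps we reach the height $N^{-1+\varepsilon}$. Now $\theta\prec1$ on the whole range, so Lemma~\ref{lem:moment} and \eqref{eq:gap} give $\|\Delta\|\prec1/(N\eta)$. The last assertion follows from the first bound in \eqref{eq:theta}, since $\varepsilon$ is arbitrary.
\end{proof}

\section{Thermalization of eigenvectors}\label{sec:eth}

Let $f$ be a real Lipschitz function on $I$, and write $\tau[f(a_i)\mid P(a)]=h(P(a))$. By Proposition~\ref{prop:sub}(i), the Cauchy transform of the measure $h\nu$ is $\int f(M_i)_{11}\,d\mu_i$. Stieltjes inversion gives, for the limiting measures,
\begin{equation}\label{eq:h}
 h(E)=\Theta_i[f]_{11}=-\frac1{\pi\rho(E)}\int f(t)\,\Im\bigl[(\omega_i(E)-tA_i)^{-1}\bigr]_{11}\,d\mu_i(t),\qquad E\in\cR .
\end{equation}
The same formula holds for $h^N$. By Proposition~\ref{prop:stab}, $h^N\to h$ locally uniformly on $\cR$.

\begin{theorem}\label{thm:eth}
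Let $\cJ\subset\cR$ be compact and $\cW=\{\alpha:|\lambda_\alpha-E|\le N^{-3/4}\}$. Uniformly in $E\in\cJ$,
\[
 \EE\sum_{\alpha,\beta\in\cW}\bigl|\langle u_\alpha,f(X_i)u_\beta\rangle-\delta_{\alpha\beta}h^N(E)\bigr|^2\prec N^{-1/8}.
\]
\end{theorem}

The window $\cW$ contains of the order of $N^{1/4}$ indices and the sum is not normalized. Thus, with probability tending to one, every eigenvector in the window satisfies the estimate.

We prove a matrix-valued version. Put $\xi_\alpha=\xi u_\alpha\in\C^d\otimes\C^N$ and
\[
 O_{\alpha\beta}[f]=(\id\otimes\Tr)\bigl(f(X_i)\xi_\alpha\xi_\beta^*\bigr)\in M_d .
\]
Theorem~\ref{thm:eth} is the $(1,1)$-entry of the following estimate.

\begin{proposition}\label{prop:eth}
Uniformly in $E\in\cJ$ we have $\EE\sum_{\alpha,\beta\in\cW}\|O_{\alpha\beta}[f]-\delta_{\alpha\beta}\Theta_i[f]\|^2\prec N^{-1/8}$.
\end{proposition}

\begin{proof}
Let $C_0\in M_d$ be Hermitian, and put $C(t)=f(t)C_0-\Tr(C_0\Theta_i[f])\,\be\be^*$. By \eqref{eq:Theta},
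\begin{equation}\label{eq:centred}
 \int\Tr\bigl(C(t)\,\Theta_i(dt)\bigr)=0 .
\end{equation}
Write $C=C(X_i)$ and $C_{\alpha\beta}=\xi_\alpha^*C\xi_\beta$. Since $\be^*\xi=1$, we have $C_{\beta\alpha}=\Tr C_0(O_{\alpha\beta}[f]-\delta_{\alpha\beta}\Theta_i[f])$. So it suffices to show that $\EE S(N^{-3/4})\prec N^{-1/8}$, where $S(\eta)$ is the sum of $|C_{\alpha\beta}|^2$ over all $\lambda_\alpha,\lambda_\beta\in[E-\eta,E+\eta]$.

\emph{Step 1: an equation for two resolvents.}
Let $z=E+\ii\eta$ with $N^{-3/4}\le\eta\le N^{-1/2}$, and let $z'\in\{z,\bar z\}$. Put $\Upsilon=\Psi(z)C\Psi(z')$, and define $\upsilon\in\fX$ by $\upsilon_l[g]=\langle g(X_l)\Upsilon\rangle$. We use the derivations belonging to $X_l$ in the identity $\EE\sum_{j,k}\partial_{jk}(g(X_l)\Upsilon)_{jk}=0$. As in \eqref{eq:ibp} this gives
\begin{multline*}
 \EE\bigl[\upsilon_l-\mu_l\upsilon[1]+\cQ_l(\gamma(z),\upsilon)+\cQ_l(\upsilon,\gamma(z'))\bigr]\\
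 =-\delta_{il}\,\EE\Bigl[\gamma_i(z)(dt)\bigl(\langle C\Psi(z')\rangle-C(t)\langle\Psi(z')\rangle\bigr)\Bigr].
\end{multline*}
Moreover $\cB_z(\upsilon)=\langle C\Psi(z')\rangle$. By Theorem~\ref{thm:local} both right hand sides are $O(1)$. Since $\eta\le1/(N\eta)$, that theorem also gives $\|\gamma(z)-\fm^+\|+\|\gamma(\bar z)-\fm^-\|\prec1/(N\eta)$. Therefore
\[
 \|\cL^\pm\,\EE\upsilon\|\prec1+\frac{\EE\|\upsilon\|}{N\eta},
\]
with the sign $+$ for $z'=z$ and the sign $-$ for $z'=\bar z$.

By Proposition~\ref{prop:stab}(ii), $\EE\upsilon$ differs from a multiple of $\Theta$ by at most this amount. By \eqref{eq:centred}, the same bound then holds for $\EE\Tr\langle C\Upsilon\rangle=\int\Tr(C\,d\EE\upsilon_i)$. The quantity
\[
 \Tr\bigl\langle C\,\Im\Psi(z)\,C\,\Im\Psi(z)\bigr\rangle=\frac1N\sum_{\alpha,\beta}\frac{\eta^2|C_{\alpha\beta}|^2}{|z-\lambda_\alpha|^2|z-\lambda_\beta|^2}\ge\frac{S(\eta)}{4N\eta^2}
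\]
is a linear combination of the two traces $\Tr\langle C\Upsilon\rangle$ and their conjugates. We conclude that
\begin{equation}\label{eq:S}
 \EE S(\eta)\prec N\eta^2+\eta\max_{z'}\EE\|\upsilon\| .
\end{equation}

\emph{Step 2: iteration.}
Put $r_\alpha=|z-\lambda_\alpha|^{-1}$ and insert \eqref{eq:lin} into $\Upsilon$. The terms containing $R$ contribute $O(\theta)$ to $\upsilon_l[g]$ for $|g|\le1$. Each entry of the remaining term has the form
\[
 \frac1N\sum_{\alpha,\beta}\frac{C_{\alpha\beta}F_{\beta\alpha}}{(z-\lambda_\alpha)(z'-\lambda_\beta)}
\]
for a matrix $F$ of bounded operator norm. Since $\frac1N\sum|F_{\beta\alpha}|^2r_\alpha r_\beta\lesssim\theta/\eta$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
 \|\upsilon\|\lesssim\theta+\Bigl(\frac\theta\eta\Bigr)^{1/2}\Bigl(\frac1N\sum_{\alpha,\beta}|C_{\alpha\beta}|^2r_\alpha r_\beta\Bigr)^{1/2}.
\end{equation}
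The last bracket is also $O(\theta/\eta)$, so $\|\upsilon\|\prec1/\eta$. With $\eta_1=N^{-1/2}$, inequality \eqref{eq:S} gives $\EE S(\eta_1)\prec1$.

Now take $\eta=N^{-3/4}$. Separating the pairs counted in $S(\eta_1)$ from the others, we bound the last bracket in \eqref{eq:CS} by a constant times $S(\eta_1)/(N\eta^2)+\theta/\eta_1$. Hence
\[
 \eta\,\EE\|\upsilon\|\prec\eta+\Bigl(\frac1{N\eta}+\frac\eta{\eta_1}\Bigr)^{1/2}\lesssim N^{-1/8},
\]
and a second application of \eqref{eq:S} finishes the proof.
\end{proof}

\section{Sine statistics}\label{sec:sine}

The \emph{sine process} is the determinantal point process on $\R$ with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$.

\begin{theorem}\label{thm:sine}
Let $E\in\cR$, and let $\rho$ be the density of $\nu$. The point process $\sum_\alpha\delta_{N\rho(E)(\lambda_\alpha-E)}$ converges in distribution to the sine process, and all its correlation measures converge vaguely.
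\end{theorem}

\begin{remark}
\begin{enumerate}[label=(\roman*)]
\item[]
\item Conjugating $H$ by $U_1^*$ shows that $X_1$ may be taken deterministic. By conditioning, the convergence in distribution also holds for independent unitarily invariant matrices whose spectra satisfy (A3) almost surely for large $N$, such as GUE and Wishart matrices.
\item Some assumption on the supports is necessary. If $D_2$ has eigenvalues $\pm1$, then $X_2X_1X_2$ has the same spectrum as $D_1$.
\end{enumerate}
\end{remark}

\subsection{Microscopic loop equations}
Since $\rho^N(E)\to\rho(E)$, we may rescale with $\rho=\rho^N(E)$. For $w,w'\in\C\setminus\R$ put
\[
 z_w=E+\frac w{N\rho},\qquad y_\alpha=N\rho(\lambda_\alpha-E),\qquad s_N(w)=\frac{G_H(z_w)-\Re m_{11}(E)}\rho .
\]
Then $s_N(w)$ equals $\sum_\alpha(w-y_\alpha)^{-1}$ up to a real constant, and
\[
 T_N(w,w'):=\partial_{w'}\frac{s_N(w)-s_N(w')}{w-w'}=\sum_\alpha\frac1{(w-y_\alpha)(w'-y_\alpha)^2}.
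\]
For fixed $w$, Theorem~\ref{thm:local} gives $\theta(z_w)\prec1$ and hence $s_N(w)\prec1$.

\begin{proposition}\label{prop:loop}
Let $w,w_1,\dots,w_r\in\C\setminus\R$, and let $\Phi$ be a polynomial evaluated at $s_N(w_1),\dots,s_N(w_r)$, with partial derivatives $\Phi_l$. Then
\begin{equation}\label{eq:loop}
 \EE\Bigl[\bigl(s_N(w)^2+\pi^2\bigr)\Phi+\sum_{l=1}^rT_N(w,w_l)\,\Phi_l\Bigr]\longrightarrow0 .
\end{equation}
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:stab} we can fix $i$ and a smooth real function $f$ such that the matrix $\kappa=\cQ_i(\Theta,\Theta)[f]$ has an entry which stays away from zero as $N\to\infty$. We evaluate both sides of \eqref{eq:ibp} at $z=z_w$.

Write $Y\approx Y'$ if $\EE\|Y-Y'\|\prec N^{-1/16}$. This relation is preserved under multiplication by random variables which are $\prec1$. Let $S$ be the sum of the four sums in Proposition~\ref{prop:eth} for the functions $g\in\{1,t,f,tf\}$. Then $S\approx0$ and $S^{1/2}\approx0$.

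\emph{The left hand side.}
Let $z_*=E+\ii N^{-7/8}$. For the same four functions $g$, formula \eqref{eq:lin} gives
\begin{multline*}
 \gamma_i(z)[g]-\gamma_i(z_*)[g]-\bigl(G_H(z)-G_H(z_*)\bigr)\Theta_i[g]\\
 =\frac1N\sum_\alpha\Bigl(\frac1{z-\lambda_\alpha}-\frac1{z_*-\lambda_\alpha}\Bigr)\bigl(O_{\alpha\alpha}[g]-\Theta_i[g]\bigr).
\end{multline*}
The indices in $\cW$ contribute $O((\theta(z)+\theta(z_*))S^{1/2})$, and the others contribute $O(N^{-1/8}\theta(z))$. By Theorem~\ref{thm:local}, $\|\gamma(z_*)-\fm^+\|\prec N^{-1/8}$. Hence
\[
 \gamma_i(z)[g]\approx\fm_i^+[g]+\delta\,\Theta_i[g],\qquad \delta=G_H(z)-m_{11}(E)=\rho\,(s_N(w)+\ii\pi).
\]
As a function of $\delta$, the expression $\cE_i(\fm^++\delta\Theta)[f]$ is a quadratic polynomial with leading coefficient $\kappa$. It vanishes at $\delta=0$, and also at $\delta=2\pi\ii\rho$, where the argument is $\fm^-$. Therefore
\begin{equation}\label{eq:left}
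 \cE_i(\gamma(z))[f]\approx\kappa\,\delta(\delta-2\pi\ii\rho)=\kappa\rho^2\bigl(s_N(w)^2+\pi^2\bigr).
\end{equation}

\emph{The right hand side.}
Let $z'=z_{w_l}$. Since $\Psi(z')\be=\xi(z'-H)^{-1}$, we have
\[
 \partial_{jk}G_H(z')=\frac1N\sum_\beta\frac{\xi_\beta^*A_i[e_{jk},X_i]\xi_\beta}{(z'-\lambda_\beta)^2}.
\]
Insert \eqref{eq:lin} for $\Psi(z)$. The term with $R$ contributes $O(N^{-3}\sum_\beta|z'-\lambda_\beta|^{-2})\prec N^{-1}$. Carrying out the sum over $j,k$ in the other term, we get
\[
 \frac1{N^2}\sum_{j,k}(f(X_i)\Psi(z))_{jk}\,\partial_{jk}G_H(z')\approx\frac1{N^3}\sum_{\alpha,\beta}\frac{\Omega_{\alpha\beta}}{(z-\lambda_\alpha)(z'-\lambda_\beta)^2},
\]
where
\[
 \Omega_{\alpha\beta}=O_{\alpha\beta}[f]A_iO_{\beta\alpha}[t]-O_{\alpha\beta}[tf]A_iO_{\beta\alpha}[1].
\]
We claim that $\Omega_{\alpha\beta}$ may be replaced by $\delta_{\alpha\beta}\kappa$. Each entry of $O_{\alpha\beta}[g]$, viewed as a matrix in $(\alpha,\beta)$, has bounded operator norm. So the row and column sums of $\|\Omega_{\alpha\beta}-\delta_{\alpha\beta}\kappa\|$ are bounded. The pairs with $\alpha\notin\cW$ therefore change the sum by $O(N^{-1/4}\theta(z'))$, and those with $\beta\notin\cW$ by $O(N^{-1/2}\theta(z))$. Inside $\cW$, the pairs with $\alpha\ne\beta$ change it by $O(S)$, and those with $\alpha=\beta$ by $O(\theta(z)S^{1/2})$. This proves the claim, and after rescaling we obtain
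\begin{equation}\label{eq:right}
 \frac1{N^2}\sum_{j,k}(f(X_i)\Psi(z))_{jk}\,\partial_{jk}s_N(w_l)\approx\kappa\rho^2\,T_N(w,w_l).
\end{equation}
Substituting \eqref{eq:left} and \eqref{eq:right} into \eqref{eq:ibp} and dividing by the chosen entry of $\kappa\rho^2$ gives \eqref{eq:loop}.
\end{proof}

\subsection{Uniqueness}
The next proposition is a version of the case $\beta=2$ of the characterization theorem of Bourgade and Huang \cite{BH}. We prove it to keep the paper self-contained. The functions $F_\sigma$ in the proof are of the kind found in formulas for averaged ratios of characteristic polynomials \cite{BS}.

We use the standard fact that an analytic function $s$ on $\C^+$ with $\Im s\le0$ satisfies $|s(w)|\le C_w|s(\ii)|$, with $C_w$ locally bounded and independent of $s$.

\begin{proposition}\label{prop:unique}
Let $s$ be a random meromorphic function on $\C$ with $s(\bar w)=\overline{s(w)}$ and $\Im s\le0$ on $\C^+$, whose poles are real and simple with positive integer residues. Assume that $\|s(\ii)\|_{L^p}\le C\sqrt p$ for all $p\ge1$, and that the expectation in \eqref{eq:loop}, formed with $s$, always vanishes. These properties determine the law of $s$.
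\end{proposition}

\begin{proof}
Let $\zeta$ be an entire function with $\zeta'/\zeta=s$. Then $|\zeta(\bar w)|=|\zeta(w)|$, and $|\zeta(x+\ii y)|$ increases with $|y|$. Consequently $|\zeta(w)/\zeta(v)|\le\exp(C'|s(\ii)|)$ locally uniformly in $w\in\C$ and $v\notin\R$. Fix a half-plane for each of $v_1,\dots,v_k$. The function
\[
 F_k(w,v)=\EE\prod_{j=1}^k\frac{\zeta(w_j)}{\zeta(v_j)}
\]
is entire in $w\in\C^k$ and analytic in $v$. It has three properties:
\begin{enumerate}[label=(\alph*)]
\item it stays bounded when one $v_j$ moves vertically to infinity;
\item it reduces to $F_{k-1}$ when $w_i=v_j$;
\item $|F_k(\bar v,v)|\le1$.
\end{enumerate}
Its derivatives at $w=v$ give all mixed moments of the values of $s$, and these determine the law. So it suffices to show by induction that $F_k$ is uniquely determined, starting from $F_0=1$.

Denote the $2k$ variables by $z_j$, with $\epsilon_j=1$ for the $w$'s and $\epsilon_j=-1$ for the $v$'s. If each $w_j$ lies in the half-plane of $v_j$, then $\Phi=\prod_l\zeta(z_l)^{\epsilon_l}=\exp\sum_j\int_{v_j}^{w_j}s$. This is a limit of polynomials in values of $s$, dominated by $\exp(C'|s(\ii)|)$. The loop equation therefore gives
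\[
 \EE\Bigl[\Bigl(s(w)^2+\pi^2+\sum_l\epsilon_l\frac{s(w)-s(z_l)}{w-z_l}\Bigr)\Phi\Bigr]=0 .
\]
Letting $w\to z_j$, we see that $F=F_k$ solves
\begin{equation}\label{eq:pde}
 \partial_j^2F+\pi^2F+\sum_{l\ne j}\epsilon_l\,\frac{\epsilon_j\partial_jF-\epsilon_l\partial_lF}{z_j-z_l}=0\qquad(1\le j\le2k).
\end{equation}
Near a point with distinct coordinates, an analytic solution is determined by its derivatives of order at most one in each variable. So the solution space has dimension at most $2^{2k}$. We claim that a basis is given by
\[
 F_\sigma=\exp\Bigl(\ii\pi\sum_j\sigma_j\epsilon_jz_j\Bigr)\prod_{\sigma_j=1,\ \sigma_l=-1}(z_j-z_l)^{-\epsilon_j\epsilon_l},\qquad\sigma\in\{\pm1\}^{2k}.
\]
These functions are linearly independent, because the exponentials are distinct. To check \eqref{eq:pde}, put $A_\pm(z)=\sum_{\sigma_l=\pm1}\epsilon_l/(z-z_l)$ and $p_j=\epsilon_j\partial_j\log F_\sigma=\ii\pi\sigma_j-A_{-\sigma_j}(z_j)$. We need
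\[
 p_j^2+\pi^2+\epsilon_j\partial_jp_j+\sum_{l\ne j}\epsilon_l\frac{p_j-p_l}{z_j-z_l}=0 .
\]
By symmetry let $\sigma_j=1$, and put $\Sigma=\sum_{\sigma_l=-1}\epsilon_lA_+(z_l)/(z_j-z_l)$. The term $\epsilon_j\partial_jp_j$ and the terms with $\sigma_l=1$ add up to $-\Sigma$. The terms with $\sigma_l=-1$ add up to $(p_j+\ii\pi)A_-(z_j)+\Sigma$. Finally $p_j^2+\pi^2=-(p_j+\ii\pi)A_-(z_j)$. This proves the claim.

By analytic continuation, the difference of the functions $F_k$ belonging to two laws equals $\sum_\sigma c_\sigma F_\sigma$ on the whole domain. By (a), $c_\sigma=0$ unless $\sigma(v_j)=-\sgn\Im v_j$ for all $j$, since the other terms grow exponentially.

By (b) and induction, the difference vanishes on $w_i=v_j$. There $F_\sigma$ vanishes if $\sigma(w_i)\ne\sigma(v_j)$. The other $F_\sigma$ that are left reduce, up to sign, to distinct basis functions in $2k-2$ variables. So $c_\sigma=0$ whenever $\sigma(w_i)=\sigma(v_j)$ for some $i,j$.

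At most one term remains, and it is a multiple of $\prod_{i,j}(w_i-v_j)\exp(\pm\ii\pi\sum_j(w_j+v_j))$. This function is unbounded on $w=\bar v$. By (c) its coefficient is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sine}]
We first obtain moment bounds from the loop equations, following \cite{BMP}. Let $Z=s_N(\ii)^2+\pi^2$, and take $w=\ii$ and $\Phi=Z^{p-1}\bar Z^p$ in \eqref{eq:loop}. Since $|T_N(\ii,\pm\ii)|\le|s_N(\ii)|$ and $|s_N(\ii)|^2\le|Z|+\pi^2$, we get
\[
 \EE|Z|^{2p}\le4p\,\EE\bigl[|Z|^{2p-2}(|Z|+\pi^2)\bigr]+o(1).
\]
By H\"older's inequality $\limsup_N\|Z\|_{L^{2p}}\le Cp$, and so $\limsup_N\|s_N(\ii)\|_{L^p}\le C\sqrt p$.

Hence $(s_N)$ is tight for locally uniform convergence on $\C^+$, and all terms in \eqref{eq:loop} are uniformly integrable. Along a convergent subsequence the measures $\sum_\alpha\delta_{y_\alpha}$ converge vaguely to the representing measure of the limit $s$, which is therefore integer-valued. Thus $s$ satisfies the hypotheses of Proposition~\ref{prop:unique}. It follows that the point processes converge, and that the limit does not depend on $P$, the $D_i$ or $E$. The number of points in a bounded interval is $O(|s_N(\ii)|)$, so the correlation measures converge as well.

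To identify the limit, take $P=x_1+x_2$, and let $D_1,D_2$ be the diagonal matrices of eigenvalues of two independent GUE matrices. Conditionally on them, the above applies almost surely at any regular energy. Unconditionally, $H$ is a multiple of a GUE matrix, whose bulk limit is the sine process \cite[Chapter 3]{AGZ}.
\end{proof}

\section{Applications to free denoising}\label{sec:denoising}

\subsection{Three risks}
Let $f$ be a real continuous function on $I$. We regard $S=f(X_1)$ as the signal and $H$ as the observation. The polynomial $P$ and the spectra $D_i$ are known to the observer. We compare the \emph{free risk}, the \emph{Bayes risk} and the \emph{oracle risk}:
\begin{align*}
 r&=\bigl\|f(a_1)-\tau[f(a_1)\mid P(a)]\bigr\|_2^2=\tau(f(a_1)^2)-\int h^2\,d\nu,\\
 r_N^{\rm Bayes}&=\inf_{\widehat S}\ \EE\tr|S-\widehat S(H)|^2,\\
 r_N^{\rm oracle}&=\EE\min_{c\in\R^N}\tr\Bigl|S-\sum_\alpha c_\alpha u_\alpha u_\alpha^*\Bigr|^2=\tr f(D_1)^2-\frac1N\,\EE\sum_\alpha\langle u_\alpha,Su_\alpha\rangle^2 .
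\end{align*}
The infimum runs over all Borel maps $\widehat S$. The oracle is allowed to look at the signal when choosing the numbers $c_\alpha$. Let $\nu_s$ be the singular part of $\nu$.

\begin{theorem}\label{thm:bayes}
We have $r_N^{\rm oracle}\le r_N^{\rm Bayes}$ and
\[
 r-\|f\|_\infty^2\,\nu_s(\R)\le\liminf_{N\to\infty}r_N^{\rm oracle}\le\limsup_{N\to\infty}r_N^{\rm Bayes}\le r .
\]
In particular, if $\nu$ is absolutely continuous, then both risks converge to the free risk.
\end{theorem}

\begin{proof}
The Bayes risk is attained by the posterior mean $\widehat S(H)=\EE[S\mid H]$. The law of $(S,H)$ is invariant under simultaneous unitary conjugation. After averaging we may therefore assume that $\widehat S(UHU^*)=U\widehat S(H)U^*$ for all unitaries $U$. Then $\widehat S(H)$ commutes with every unitary that commutes with $H$, so it is diagonal in the basis $(u_\alpha)$. This gives $r_N^{\rm oracle}\le r_N^{\rm Bayes}$.

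For continuous $g$, asymptotic freeness gives $\EE\tr|S-g(H)|^2\to\|f(a_1)-g(P(a))\|_2^2$. Approximating $h$ by $g$ in $L^2(\nu)$ gives the upper bound, as in \cite{FNS}.

For the lower bound we may assume that $f$ is Lipschitz. Let $\cJ\subset\cR$ be a finite union of compact intervals, and cover it by $O(N^{3/4})$ windows. Theorem~\ref{thm:eth} and the uniform convergence $h^N\to h$ give
\[
 \frac1N\,\EE\sum_{\lambda_\alpha\in\cJ}\bigl|\langle u_\alpha,Su_\alpha\rangle-h(\lambda_\alpha)\bigr|^2\longrightarrow0 .
\]
For the other indices we use $|\langle u_\alpha,Su_\alpha\rangle|\le\|f\|_\infty$. Hence
\[
 \limsup_{N\to\infty}\frac1N\,\EE\sum_\alpha\langle u_\alpha,Su_\alpha\rangle^2\le\int_\cJ h^2\,d\nu+\|f\|_\infty^2\,\nu(\R\setminus\cJ).
\]
Let $\cJ$ increase to $\cR$. By Theorem~\ref{thm:regular} and Proposition~\ref{prop:stab}(i), $\nu(\R\setminus\cR)=\nu_s(\R)$.
\end{proof}

\subsection{Examples}

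\begin{example}
Suppose that the $\mu_i$ have no atoms and have algebraic Cauchy transforms, as is the case for semicircle, arcsine and atomless Marchenko--Pastur distributions. Then $\nu$ has no atoms \cite{SS} and has an algebraic Cauchy transform \cite{An}, so it is absolutely continuous. Hence the free denoiser \eqref{eq:h} is asymptotically Bayes optimal for every $P$ satisfying (A1).
\end{example}

\begin{example}
The theorem fails for composite polynomials. Let $a_1,a_2$ be standard semicircular, $P=(x_1+x_2)^2$ and $f(t)=t$. By symmetry $\tau[a_1\mid P(a)]=0$, so $r=1$. However, an eigenbasis of $X_1+X_2$ is also one of $H$, and the oracle can choose the matrix $(X_1+X_2)/2$. Its risk tends to $1/2$.
\end{example}

\begin{thebibliography}{99}

\bibitem{An} G.~W. Anderson, \emph{Preservation of algebraicity in free probability}, arXiv:1406.6664.

\bibitem{AGZ} G.~W. Anderson, A.~Guionnet and O.~Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.

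\bibitem{BES} Z.~Bao, L.~Erd\H{o}s and K.~Schnelli, \emph{Local law of addition of random matrices on optimal scale}, Comm. Math. Phys. 349 (2017).

\bibitem{BMS} S.~T. Belinschi, T.~Mai and R.~Speicher, \emph{Analytic subordination theory of operator-valued free additive convolution and the solution of a general random matrix problem}, J. Reine Angew. Math. 732 (2017).

\bibitem{BS} A.~Borodin and E.~Strahov, \emph{Averages of characteristic polynomials in random matrix theory}, Comm. Pure Appl. Math. 59 (2006).

\bibitem{BH} P.~Bourgade and J.~Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.

\bibitem{BMP} P.~Bourgade, K.~Mody and M.~Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. 390 (2022).

\bibitem{BABP} J.~Bun, R.~Allez, J.-P. Bouchaud and M.~Potters, \emph{Rotational invariant estimator for general noisy matrices}, IEEE Trans. Inform. Theory 62 (2016).

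\bibitem{CLS} A.~Celestino, F.~Lehner and K.~Szpojankowski, \emph{Polynomials in $c$-free random variables with applications to free denoising}, arXiv:2603.21372.

\bibitem{CL} Z.~Che and B.~Landon, \emph{Local spectral statistics of the addition of random matrices}, Probab. Theory Related Fields 175 (2019).

\bibitem{DJ} X.~Ding and H.~C. Ji, \emph{Local laws for multiplication of random matrices}, Ann. Appl. Probab. 33 (2023).

\bibitem{Du} P.~L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, 1970.

\bibitem{EKN} L.~Erd\H{o}s, T.~Kr\"uger and Yu.~Nemish, \emph{Local laws for polynomials of Wigner matrices}, J. Funct. Anal. 278 (2020).

\bibitem{EH} D.~E. Evans and R.~H{\o}egh-Krohn, \emph{Spectral properties of positive maps on $C^*$-algebras}, J. London Math. Soc. (2) 17 (1978).

\bibitem{FNS} M.~F\'evrier, A.~Nica and K.~Szpojankowski, \emph{Free denoising via overlap measures and $c$-freeness techniques}, arXiv:2412.20792.

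\bibitem{FG} A.~Figalli and A.~Guionnet, \emph{Universality in several-matrix models via approximate transport maps}, Acta Math. 217 (2016).

\bibitem{GHW} A.~Guionnet, J.~Huang and X.~Wang, \emph{Bulk universality for polynomials of Wigner matrices}, arXiv:2612.10014.

\bibitem{HKV} J.~W. Helton, I.~Klep and J.~Vol\v{c}i\v{c}, \emph{Geometry of free loci and factorization of noncommutative polynomials}, Adv. Math. 331 (2018).

\bibitem{Ka} V.~Kargin, \emph{Subordination for the sum of two random matrices}, Ann. Probab. 43 (2015).

\bibitem{LP} O.~Ledoit and S.~P\'ech\'e, \emph{Eigenvectors of some large sample covariance matrix ensembles}, Probab. Theory Related Fields 151 (2011).

\bibitem{Le} F.~Lehner, \emph{On the computation of spectra in free probability}, J. Funct. Anal. 183 (2001).

\bibitem{LS} F.~Lehner and K.~Szpojankowski, \emph{Free integral calculus I}, preprint, 2023.

\bibitem{PV} L.~Pastur and V.~Vasilchuk, \emph{On the law of addition of random matrices}, Comm. Math. Phys. 214 (2000).

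\bibitem{SS} D.~Shlyakhtenko and P.~Skoufranis, \emph{Freely independent random variables with non-atomic distributions}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem{V91} D.~Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. 104 (1991).

\bibitem{V00} D.~Voiculescu, \emph{The coalgebra of the free difference quotient and free probability}, Internat. Math. Res. Notices (2000), no.~2.

\bibitem{Vo} J.~Vol\v{c}i\v{c}, \emph{Free Bertini's theorem and applications}, Proc. Amer. Math. Soc. 148 (2020); arXiv:1908.08948.

\end{thebibliography}

\end{document}
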